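\documentclass[twoside,10pt]{amsart}

\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage[T1]{fontenc}
\usepackage{enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exem}[thm]{Example}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\CC{\mathbb{C}}
\def\FF{\mathbb{F}}
\def\A{\mathbb{A}}
\def\PP{\mathbb{P}}
\def\cO{\mathcal{O}}
\def\cC{\mathcal{C}}
\def\m{\mathfrak{m}}
\def\irr{\mathrm{irr}}
\def\trdeg{\mathrm{trdeg}}

\begin{document}

\title[The degree of irrationality of hypersurfaces]{The degree of irrationality of hypersurfaces of arbitrary dimension}
\author{Claude}
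\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a very general complex hypersurface of degree $d$ has degree of irrationality at least $d/2-o(d)$, uniformly in its dimension, and that the same bound holds for maps to ruled varieties. We deduce that the degree of irrationality of Fano manifolds can grow linearly with the dimension, and that it is unbounded among unirational manifolds.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Let $X\subset\PP^{n+1}$ be a smooth complex hypersurface of degree $d\geq 2$. The \emph{degree of irrationality} $\irr(X)$ is the least degree of a dominant rational map $X\dashrightarrow\PP^n$. Projection from a point of $X$ shows that $\irr(X)\leq d-1$, and a classical theorem of M.~Noether asserts that this is an equality for plane curves. In higher dimensions, the problem of estimating $\irr(X)$ is well understood when the canonical bundle is sufficiently positive. One has $\irr(X)\geq d-n$ for $d\geq n+3$ \cite{BCD}, and $\irr(X)=d-1$ if $X$ is very general and $d\geq 2n+1$ \cite{BDELU}.

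Much less is known when $d\leq n+1$, since $X$ then carries no holomorphic forms of positive degree. Using the differential forms found by Koll\'ar on degenerations in positive characteristic \cite{Kollar}, Chen and Stapleton proved that $\irr(X)\geq \frac14\sqrt{n+2}$ for very general $X$ of degree $d\geq n+1-\frac14\sqrt{n+2}$ \cite{CS}. Their estimates were recently improved by Fiammengo \cite{Fiammengo}. These results require $d$ to grow linearly with $n$. The obstructions to stable rationality reach much further: after the logarithmic bounds of \cite{Schreieder,LS}, it is now known that very general hypersurfaces of degree $d\geq 4$ are stably irrational in every dimension \cite{Hotchkiss,BBPZ}. However, this only gives $\irr(X)\geq 2$. It leaves open the possibility that every hypersurface of given degree and large enough dimension is birational to a double cover of projective space.

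In this article, we determine the order of magnitude of $\irr(X)$ for very general $X$, with no restriction on the dimension. Our main result (Theorem \ref{thm:main}) contains the following statement.

\begin{thm*}
Let $p$ be a prime number, and let $X$ be a very general hypersurface of degree $d\geq 2p+2$ and dimension $n\geq 2$ over an algebraically closed field of characteristic different from $p$. Then every dominant rational map from $X$ to a ruled variety of dimension $n$ has degree at least $p$.
\end{thm*}

Over $\CC$, it follows that
\[
d/2-d^{0.525}\leq \irr(X)\leq d-1
\]
for all $n$, as soon as $d$ exceeds an absolute constant. Taking $d=n+1$ gives Fano manifolds whose degree of irrationality is linear in their dimension. Taking $n$ very large gives unirational manifolds with arbitrarily large degree of irrationality. We also obtain explicit examples defined over $\Q$. We do not determine the exact value of $\irr(X)$: the factor $2$ between the two bounds cannot be removed with the degeneration used here (Remark \ref{rem:limit}).

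The proof rests on the polynomial
\[
W=y_1^p+y_1y_2^p+y_2y_3^p+\dots+y_{n-1}y_n^p.
\]
The hypersurface $W=1$ has degree $p+1$ and an automorphism $\sigma$ of order $p^n$. A suitable power of $\sigma$ fixes a single divisor, which is the same hypersurface in one variable less. By descending along these divisors we construct an equivariant birational invariant with values in $\FF_p$. It does not vanish on this hypersurface, it vanishes in the presence of an equivariant ruling, and it satisfies a degree formula for maps of degree less than $p$. A very general hypersurface $X$ has no such automorphism, but it degenerates to a hypersurface with equation $W^2+W=g(t)$. The latter is fibred over a hyperelliptic curve, and $\sigma$ reappears as the monodromy around one of the fibres. The conjugate fibre is smooth, and this asymmetry is what excludes rulings transverse to the fibration.

Several ingredients come from earlier work. The specialization of ruledness is due to Matsusaka \cite{Matsusaka}, and its extension to maps of bounded degree to ruled varieties is due to Chen and Stapleton \cite{CS}. We derive the version we need from the ruled residue theorem of Ohm \cite{Ohm}. Our Lemma \ref{lem:exceptional} is an equivariant form of Abhyankar's theorem that exceptional divisors are ruled \cite{Abhyankar}. The idea of building equivariant birational invariants from fixed loci and their normal weights is that of Kontsevich, Pestun and Tschinkel \cite{KPT}, and the divisors that we count are close to the incompressible divisors of Kresch and Tschinkel \cite{KT}. Finally, Theorem \ref{thm:mass} is analogous to the degree formulas of Rost and Merkurjev \cite{Merkurjev}, although it is not deduced from them.

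\subsection*{Conventions}
We fix a prime number $p$ and an algebraically closed field $k$ in which $p$ is invertible. A \emph{function field} is a finitely generated extension of $k$. Varieties are integral, and a variety is \emph{ruled} if it is birational to $S\times\PP^1$ for some variety $S$. The degree of a dominant rational map is the degree of the corresponding field extension, which need not be separable. As in \cite{LS}, a hypersurface is \emph{very general} if it has an equation whose coefficients are algebraically independent over the prime field. Over $\CC$, this holds outside a countable union of proper closed subsets of the parameter space. If $v$ is a valuation, we denote by $\cO_v$, $\m_v$ and $\kappa(v)$ its ring, maximal ideal and residue field.

\section{Valuations}

We collect here the classical results on valuations that are used in the sequel.

\subsection{Extensions of valuations}

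Let $F\subset F'$ be a finite field extension and let $v$ be a valuation of $F$. Then $v$ extends to $F'$, and the ramification indices and residue degrees of its extensions satisfy
\begin{equation}\label{eq:fundamental}
\sum_{v'\mid v}e(v'/v)\,[\kappa(v'):\kappa(v)]\leq [F':F]
\end{equation}
by \cite[VI, \S 8.3]{Bourbaki}. If $L\subset F$ is an arbitrary extension and $w$ is the restriction of $v$ to $L$, then
\begin{equation}\label{eq:trdeg}
\trdeg(\kappa(v)/\kappa(w))\leq\trdeg(F/L).
\end{equation}
When the right-hand side is finite, this inequality is strict if $w$ is trivial and $v$ is not \cite[VI, \S 10.3]{Bourbaki}. For simple transcendental extensions, one has the following result.

\begin{thm}[Ohm \cite{Ohm}]\label{thm:ohm}
Let $v$ be a valuation of a rational function field $L(T)$ and let $w$ be its restriction to $L$. If $\kappa(v)$ is not algebraic over $\kappa(w)$, then it is a rational function field in one variable over a finite extension of $\kappa(w)$.
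\end{thm}

\subsection{Divisorial valuations}

Let $F$ be a function field. A \emph{divisorial valuation} of $F$ is a surjective valuation $v:F^\times\to\Z$, trivial on $k$, such that $\trdeg(\kappa(v)/k)=\trdeg(F/k)-1$.

Let $R$ be a local $k$-algebra essentially of finite type with fraction field $F$, and suppose that $R$ is dominated by $v$. The \emph{quadratic transform} of $R$ along $v$ is the local ring, at the centre of $v$, of the blow-up of the maximal ideal of $R$. It is regular if $R$ is.

\begin{thm}[Zariski, see {\cite[Lemma 2.45]{KM}}]\label{thm:zariski}
If $v$ is divisorial, the sequence of iterated quadratic transforms of $R$ along $v$ reaches $\cO_v$ after finitely many steps.
\end{thm}

Since $v$ has a centre on any projective model of $F$, the ring $\cO_v$ is essentially of finite type over $k$ and $\kappa(v)$ is a function field. In particular the integral closure of $\cO_v$ in a finite extension of $F$ is a finite $\cO_v$-module. Therefore \eqref{eq:fundamental} \emph{is an equality when $v$ is divisorial}.

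The extensions of a divisorial valuation to a finite extension of $F$ are divisorial once normalized. By \eqref{eq:trdeg}, so is its restriction to a subfield $k\subset L\subset F$, unless this restriction is trivial. We always normalize extensions and restrictions in this way.

\section{Fields with an automorphism}

\begin{defin}
A \emph{$\sigma$-field} is a function field $F$ together with a $k$-automorphism $\sigma$ whose order is a power of $p$ (possibly $1$). An \emph{extension} of $\sigma$-fields is a $k$-embedding commuting with $\sigma$. A divisorial valuation $v$ of $F$ is \emph{invariant} if $v\circ\sigma=v$.
\end{defin}

The residue field of an invariant divisorial valuation is again a $\sigma$-field. Since $k$ is algebraically closed and $p$ is invertible in $k$, any $k$-vector space with an automorphism of $p$-power order is spanned by eigenvectors.

\subsection{Rulings}

\begin{defin}
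A $\sigma$-field $F$ is \emph{$\sigma$-ruled} if $F=L(T)$, where $L$ is a subfield containing $k$ and stable under $\sigma$, the element $T$ is transcendental over $L$, and $\sigma(T)\in k^\times T$.
\end{defin}

\begin{lem}\label{lem:exceptional}
Let $v$ be an invariant divisorial valuation of a $\sigma$-field $F$. Suppose that $v$ dominates a $\sigma$-stable regular local ring $R$, essentially of finite type over $k$, with fraction field $F$. If $\dim R\geq 2$, then $\kappa(v)$ is $\sigma$-ruled.
\end{lem}

\begin{proof}
The quadratic transforms of $R$ along $v$ are regular, and they are $\sigma$-stable because $v$ is invariant. By Theorem \ref{thm:zariski}, we may replace $R$ by the last ring of dimension at least $2$ in the sequence of transforms. Let $\m$ be its maximal ideal and $\kappa$ its residue field. Then $\cO_v$ is the local ring at the generic point of the exceptional divisor of the blow-up of $\m$.

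The $k$-vector space $\m/\m^2$ is spanned by eigenvectors of $\sigma$. We can thus find among them a $\kappa$-basis $x_1,\ldots,x_r$, where $r=\dim R\geq 2$. We have $\kappa(v)=\kappa(x_2/x_1,\ldots,x_r/x_1)$, and the $x_i/x_1$ are eigenvectors which are algebraically independent over $\kappa$. It suffices to take $T=x_r/x_1$ and $L=\kappa(x_2/x_1,\ldots,x_{r-1}/x_1)$.
\end{proof}

\begin{lem}\label{lem:vertical}
Let $F=L(T)$ be $\sigma$-ruled as in the definition, and let $v$ be an invariant divisorial valuation of $F$ which is not trivial on $L$. Then $\kappa(v)$ is $\sigma$-ruled.
\end{lem}

\begin{proof}
The restriction $w$ of $v$ to $L$ is an invariant divisorial valuation. Replacing $T$ by $T^{-1}$ if necessary, we may suppose that $v(T)\geq 0$. Let $R$ be the localization of $\cO_w[T]$ at the prime ideal $\m_v\cap\cO_w[T]$, which contains $\m_w$. The ring $R$ is regular, $\sigma$-stable, essentially of finite type over $k$, and of dimension $1$ or $2$. In the first case $R=\cO_v$ and $\kappa(v)=\kappa(w)(T)$. In the second case Lemma \ref{lem:exceptional} applies.
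\end{proof}

\subsection{Small extensions}

\begin{defin}
An extension of $\sigma$-fields is \emph{small} if it is finite of degree less than $p$. Two $\sigma$-fields are \emph{linked} if they can be joined by a finite chain of small extensions, each going in either direction.
\end{defin}

Isomorphisms are small extensions. We do not bound the length of the chain.

\begin{lem}\label{lem:small}
Let $F\subset F'$ be a small extension. Let $v'$ be a divisorial valuation of $F'$ and let $v$ be its restriction to $F$.
\begin{enumerate}[(i)]
\item The automorphism $\sigma$ has the same order on $F$ and on $F'$.
\item The valuations $v$ and $v'$ have the same stabilizer in $\langle\sigma\rangle$. In particular, $v$ is invariant if and only if $v'$ is.
\item If they are invariant, then $\kappa(v)\subset\kappa(v')$ is a small extension.
\end{enumerate}
\end{lem}

\begin{proof}
A power of $\sigma$ which is trivial on $F$ generates a $p$-subgroup of $\mathrm{Aut}(F'/F)$. As the latter group has fewer than $p$ elements, we get (i). The stabilizer of $v'$ is contained in that of $v$. Conversely, the stabilizer of $v$ is a $p$-group which permutes the extensions of $v$. By \eqref{eq:fundamental} there are fewer than $p$ of these, so it fixes each of them. This proves (ii), and (iii) follows from \eqref{eq:fundamental}.
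\end{proof}

\section{A degree formula}

The aim of this section is to exhibit, in every positive dimension, a hypersurface of degree $p+1$ whose function field is not linked to any $\sigma$-ruled field.

\subsection{Chain hypersurfaces}

For $m\geq 2$ and a scalar $c$, consider the equation
\begin{equation}\label{eq:chain}
y_0y_1^p+y_1y_2^p+\dots+y_{m-1}y_m^p=c\,y_0^{p+1}
\end{equation}
in the homogeneous coordinates of $\PP^m$.

\begin{lem}\label{lem:smooth}
Over any ring in which $p$ and $c$ are invertible, the hypersurface \eqref{eq:chain} is smooth with geometrically integral fibres.
\end{lem}

\begin{proof}
It suffices to prove smoothness over an algebraically closed field, since a smooth projective hypersurface of positive dimension is integral. Set $M_i=y_{i-1}y_i^p$ and $\Phi=M_1+\dots+M_m-cy_0^{p+1}$. We have
\[
y_m\,\partial_m\Phi=pM_m,\qquad y_i\,\partial_i\Phi=pM_i+M_{i+1}\quad(1\leq i<m).
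\]
At a singular point all the $M_i$ therefore vanish, and $\Phi=0$ gives $y_0=0$. The vanishing of $\partial_0\Phi=y_1^p-(p+1)cy_0^p$ then gives $y_1=0$. Finally, the vanishing of $\partial_i\Phi=py_{i-1}y_i^{p-1}+y_{i+1}^p$ gives $y_{i+1}=0$ successively for $i=1,\ldots,m-1$. Thus there is no singular point.
\end{proof}

Set $\zeta_0=1$, let $\zeta_1\in k$ be a primitive $p$-th root of unity, and choose $\zeta_i\in k$ with $\zeta_i^{-p}=\zeta_{i-1}$ for $i\geq 2$. Then $\zeta_i$ has order $p^i$, and the substitution $y_i\mapsto\zeta_iy_i$ preserves every monomial of \eqref{eq:chain}.

\begin{nota}
For $m\geq 2$, we denote by $X_m\subset\PP^m_k$ the hypersurface \eqref{eq:chain} with $c=1$. We denote by $F_m$ its function field, endowed with the automorphism $\sigma$ induced by $y_i\mapsto\zeta_iy_i$. We write $\cC_m$ for the class of $\sigma$-fields linked to $F_m$.
\end{nota}

Every $F\in\cC_m$ has transcendence degree $m-1$, and $\sigma$ has order exactly $p^m$ on $F$ by Lemma \ref{lem:small}. For such a field we set
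\[
\tau=\sigma^{p^{m-1}},
\]
an automorphism of order $p$. On $X_m$, it multiplies $y_m$ by a primitive $p$-th root of unity and fixes the other coordinates. Its fixed locus is thus
\begin{equation}\label{eq:fixed}
X_m^\tau=\big(X_m\cap\{y_m=0\}\big)\ \sqcup\ \{(0:\dots:0:1)\}.
\end{equation}
For $m\geq 3$, the first term is $X_{m-1}$ with its automorphism $\sigma$.

\subsection{Weights}

Let $F\in\cC_m$. Since $\tau\neq 1$, it has an eigenvector in $F$ with eigenvalue different from $1$. Taking a suitable power, we find $\theta\in F^\times$ such that $\tau(\theta)=\zeta_1\theta$.

\begin{lem}\label{lem:weight}
Let $v$ be a divisorial valuation of $F$ such that $\tau$ preserves $v$ and acts trivially on $\kappa(v)$. Then the class $\lambda(v)$ of $v(\theta)$ in $\FF_p$ is nonzero and does not depend on $\theta$.
\end{lem}

\begin{proof}
The automorphism $\tau$ acts $\kappa(v)$-linearly on the line $\m_v/\m_v^2$, hence by a $p$-th root of unity $\epsilon$. It then acts on $\m_v^j/\m_v^{j+1}$ by $\epsilon^j$ for every $j\in\Z$. Taking $j=v(\theta)$, we obtain $\epsilon^{v(\theta)}=\zeta_1$, and both claims follow.
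\end{proof}

We call $\lambda(v)$ the \emph{weight} of $v$. Suppose that $F\subset F'$ is a small extension, that $v'$ extends $v$, and that both valuations satisfy the hypothesis of the lemma. Computing both weights with the same $\theta\in F$, we get
\begin{equation}\label{eq:weight}
\lambda(v')=e(v'/v)\,\lambda(v).
\end{equation}

\subsection{Construction of the invariant}

\begin{thm}\label{thm:mass}
For every $m\geq 2$, the following statements hold.
\begin{enumerate}[(i)]
\item There is a function $\mu_m:\cC_m\to\FF_p^\times$ such that $\mu_m(F')=[F':F]\,\mu_m(F)$ for every small extension $F\subset F'$ in $\cC_m$.
\item No member of $\cC_m$ is $\sigma$-ruled.
\end{enumerate}
\end{thm}

\begin{proof}
The degree of a small extension is a unit in $\FF_p$. To prove (i), it is therefore enough to construct a function $\mu_m:\cC_m\to\FF_p$ which satisfies the degree formula and does not vanish on $F_m$. We prove (i) and (ii) together by induction on $m$.

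\medskip
\noindent\emph{The case $m=2$.} A field $F\in\cC_2$ is the function field of a smooth projective curve, whose closed points are the divisorial valuations of $F$. The $\sigma$-orbits of length exactly $p$ consist of fixed points of $\tau=\sigma^p$, so there are finitely many of them. Their points have weights, and the weight is constant on each orbit because $\sigma(\theta)$ is another possible choice of $\theta$. We set
\[
\mu_2(F)=\sum_v\lambda(v),
\]
where $v$ runs through representatives of the orbits of length $p$.

Let $F\subset F'$ be small. By Lemma \ref{lem:small}(ii), the extensions to $F'$ of these representatives form a set of representatives of the orbits of length $p$ for $F'$. As all the residue fields are equal to $k$, the degree formula follows from \eqref{eq:weight} and the equality in \eqref{eq:fundamental}.

By \eqref{eq:fixed}, the fixed points of $\tau$ on $X_2$ are $(0:1:0)$, $(0:0:1)$ and the points $(1:\eta:0)$ with $\eta^p=1$. The first two are fixed by $\sigma$, and the others form a single orbit. Hence $\mu_2(F_2)\neq 0$ by Lemma \ref{lem:weight}, which proves (i).

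A $\sigma$-ruled member of $\cC_2$ would be of the form $k(T)$, with $\sigma$ multiplying $T$ by a root of unity of order $p^2$. All orbits would have length $1$ or $p^2$, and $\mu_2$ would vanish on this field. This proves (ii).

\medskip
\noindent\emph{Proof of (i) for $m\geq 3$.} For $F\in\cC_m$, let $S(F)$ be the set of invariant divisorial valuations $v$ of $F$ such that $\kappa(v)\in\cC_{m-1}$. For such a valuation, $\sigma$ has order $p^{m-1}$ on $\kappa(v)$. Thus $\tau$ acts trivially on $\kappa(v)$, and $\lambda(v)$ is defined.

We first determine $S(F_m)$. A valuation $v\in S(F_m)$ has a centre on the smooth projective variety $X_m$, and the local ring at this centre is $\sigma$-stable. By induction $\kappa(v)$ is not $\sigma$-ruled, so the centre is a divisor by Lemma \ref{lem:exceptional}. This divisor is fixed pointwise by $\tau$. As $\dim X_m\geq 2$, it is $X_{m-1}$ by \eqref{eq:fixed}. Conversely, the valuation of the divisor $X_{m-1}$ is invariant with residue field $F_{m-1}$. Hence $S(F_m)$ has exactly one element.

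If $F\subset F'$ is a small extension in $\cC_m$, Lemma \ref{lem:small} shows that $S(F')$ is the set of all extensions of the elements of $S(F)$. In particular, one of these sets is finite if and only if the other is. It follows that $S(F)$ is finite for every $F\in\cC_m$, and we can set
\[
\mu_m(F)=\sum_{v\in S(F)}\lambda(v)\,\mu_{m-1}(\kappa(v)).
\]
For $F=F_m$ the sum has a single term, which is nonzero. For a small extension $F\subset F'$, we use \eqref{eq:weight}, the degree formula for $\mu_{m-1}$ and the equality in \eqref{eq:fundamental} to compute
\begin{align*}
\mu_m(F')&=\sum_{v\in S(F)}\ \sum_{v'\mid v}\lambda(v')\,\mu_{m-1}(\kappa(v'))\\
&=\sum_{v\in S(F)}\lambda(v)\,\mu_{m-1}(\kappa(v))\sum_{v'\mid v}e(v'/v)\,[\kappa(v'):\kappa(v)]\\
&=[F':F]\,\mu_m(F).
\end{align*}

\medskip
\noindent\emph{Proof of (ii) for $m\geq 3$.} Suppose that $F=L(T)\in\cC_m$ is $\sigma$-ruled. The set $S(F)$ is not empty, since $\mu_m(F)\neq 0$. Let $v\in S(F)$. By induction $\kappa(v)$ is not $\sigma$-ruled, so $v$ is trivial on $L$ by Lemma \ref{lem:vertical}. Then $L$ embeds equivariantly in $\kappa(v)$, and $\tau$ acts trivially on $L$. As $\tau\neq 1$ on $F$, we have $\tau(T)=\eta T$ for a primitive $p$-th root of unity $\eta$.

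If we had $v(T)=0$, the residue of $T$ would be an element of $\kappa(v)$ not fixed by $\tau$. Therefore $v$ is one of the two valuations $v_0$ and $v_\infty$ of $L(T)/L$ given by $T=0$ and $T=\infty$. Both are invariant and have the $\sigma$-field $L$ as residue field, so $L\in\cC_{m-1}$ and $S(F)=\{v_0,v_\infty\}$. We may take for $\theta$ a power of $T$, which shows that $\lambda(v_\infty)=-\lambda(v_0)$. We obtain
\[
\mu_m(F)=\big(\lambda(v_0)+\lambda(v_\infty)\big)\,\mu_{m-1}(L)=0,
\]
contradicting (i).
\end{proof}

\begin{rem}
The projections of $X_m$ from $(0:\dots:0:1)$ and from $(1:0:\dots:0)$ exhibit $F_m$ as an extension of $\sigma$-ruled fields, of degrees $p$ and $p+1$ respectively. Thus one cannot allow the degree $p$ in the definition of a small extension, nor all the degrees prime to $p$.
\end{rem}

\section{A fibration over a hyperelliptic curve}\label{sec:fibration}

From now on, we fix integers $n\geq 2$ and $d\geq 2p+2$, and we set
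\[
W(y)=y_1^p+y_1y_2^p+\dots+y_{n-1}y_n^p.
\]
The equation $W=c$ is the affine form of \eqref{eq:chain} for $m=n$. In this section, we use it to construct a hypersurface of degree $d$ which has no map of degree less than $p$ to a ruled variety.

\subsection{The base curve}

We choose a polynomial $g\in k[t]$ of degree $d$ with $g(0)=0$ and $g'(0)=1$ as follows. If $\mathrm{char}(k)=2$, we take $g=t^d+t^{d-1}+t$. Otherwise, we choose distinct nonzero $c_1,\ldots,c_d\in k$ with sum $4$, and we define $g$ by $1+4g=\prod_i(1+c_it)$. In both cases, the affine curve
\[
H^\circ:\quad a^2+a=g(t)
\]
is smooth and integral. Its smooth projective model $H$ is a double cover of the $t$-line, of genus $\lfloor (d-1)/2\rfloor\geq p$. The fibre over $t=0$ consists of the point $P$ where $a=0$ and the point $Q$ where $a=-1$. The function $t$ is a local parameter at both points. The function $a/t=g(t)/(t(1+a))$ is regular at $P$ with value $1$.

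\begin{lem}\label{lem:norm}
Let $L$ be an extension of $k$ and let $M=L(T,t)$, where $T$ and $t$ are each transcendental over $L$. If $[M:L(T)]<p$, then the equation $a^2+a=g(t)$ has no solution $a\in M$.
\end{lem}

\begin{proof}
Replacing $M$ by its compositum with an algebraic closure of $L$ does not increase the degree, so we may suppose that $L$ is algebraically closed. Let $\Gamma$ be the smooth projective curve over $L$ with function field $M$. A solution $a$ defines a finite morphism $\pi:\Gamma\to H_L$. If $r$ is its degree, then $[M:L(t)]=2r$.

Any $f\in L(H)\setminus L(t)$ satisfies $L(H)=L(t,f)$. Riemann's inequality \cite[Corollary 3.11.4]{Stichtenoth} then bounds the genus of $H$ by $(\deg t-1)(\deg f-1)=\deg f-1$. Consequently, every function on $H_L$ of degree at most $p$ lies in $L(t)$.

Let $\chi$ be the characteristic polynomial of $T$ for the extension $M/L(H)$. For $c\in L$, the value $\chi(c)$ is the norm of $c-T$. Its divisor of poles is bounded by the push-forward under $\pi$ of the divisor of poles of $T$, which has degree $[M:L(T)]<p$. Hence $\chi(c)\in L(t)$ for all $c\in L$. By interpolation, the coefficients of $\chi$ lie in $L(t)$. Since $\chi$ is monic of degree $r$ and $\chi(T)=0$, we get $[M:L(t)]\leq r$, a contradiction.
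\end{proof}

\subsection{Two fibres}

Let $Y\subset\A^{n+1}_k$ be the hypersurface of degree $d$ defined by
\begin{equation}\label{eq:Y}
W(y)^2+W(y)-g(t)=0.
\end{equation}
Its coordinate ring is $k[H^\circ][y_1,\ldots,y_n]/(W-a)$. This ring is free over $k[H^\circ]$, because $W$ is monic in $y_1$. Moreover, the generic fibre of $Y\to H^\circ$ is geometrically integral by Lemma \ref{lem:smooth}. Thus $Y$ is integral of dimension $n$, and the polynomial \eqref{eq:Y} is irreducible.

Let $H'\to H$ be the cyclic cover of smooth projective curves obtained by adjoining a root $s$ of $s^{p^n}=t$. It is totally ramified over $P$ and $Q$. We denote by $P'$ and $Q'$ the points above them, at both of which $s$ is a local parameter. Since the generic fibre of $Y\to H^\circ$ is geometrically integral,
\[
F=k(Y)(s)
\]
is a cyclic extension of $k(Y)$ of degree $p^n$.

Define integers $w_0,\ldots,w_n$ by $w_0=0$ and $w_i=p^{n-1}-p^{n-2}+\dots+(-1)^{i-1}p^{n-i}$. They satisfy
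\begin{equation}\label{eq:w}
w_{i-1}+pw_i=p^n\qquad(1\leq i\leq n),
\end{equation}
and $w_n$ is prime to $p$. Let $\xi$ be the primitive $p^n$-th root of unity such that $\xi^{-w_n}=\zeta_n$. By \eqref{eq:w} and descending induction, we have $\xi^{-w_i}=\zeta_i$ for all $i$. We make $F$ into a $\sigma$-field by letting $\sigma$ act trivially on $k(Y)$ and setting $\sigma(s)=\xi s$.

\begin{lem}\label{lem:P}
There is an invariant divisorial valuation $v$ of $F$ such that $v(s)>0$, $v(a)>0$ and $\kappa(v)\simeq F_n$ as a $\sigma$-field.
\end{lem}

\begin{proof}
Set $z_i=s^{-w_i}y_i$. Then $\sigma(z_i)=\zeta_iz_i$, and \eqref{eq:w} gives $W(z)=W(y)/t=a/t$. Hence $F$ is the function field of the hypersurface \eqref{eq:chain} over $\cO_{H',P'}$, written in the coordinates $z_i$, with $m=n$ and $c=a/t$. This hypersurface is smooth over $\cO_{H',P'}$ by Lemma \ref{lem:smooth}, and $\sigma$ acts on it. As $c(P')=1$, its special fibre is $X_n$ with its automorphism $\sigma$. We take for $v$ the valuation of this fibre.
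\end{proof}

\begin{lem}\label{lem:Q}
If $v$ is an invariant divisorial valuation of $F$ such that $v(s)>0$ and $v(a+1)>0$, then $\kappa(v)\notin\cC_n$.
\end{lem}

\begin{proof}
The hypothesis means that $v$ dominates $\cO_{H',Q'}$. The field $F$ is the function field of the hypersurface \eqref{eq:chain} over this ring, written in the coordinates $y_i$, with $m=n$ and $c=a$. As $a(Q')=-1$, this hypersurface is smooth and projective over $\cO_{H',Q'}$. The automorphism $\sigma$ acts on it through the base, and so acts trivially on the special fibre.

By properness, $v$ has a centre in the special fibre. If this centre is the generic point of the fibre, then $\sigma$ acts trivially on $\kappa(v)$, whereas it has order $p^n$ on the members of $\cC_n$. Otherwise, $\kappa(v)$ is $\sigma$-ruled by Lemma \ref{lem:exceptional}, and we conclude by Theorem \ref{thm:mass}(ii).
\end{proof}

\subsection{Maps to ruled varieties}

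\begin{prop}\label{prop:Y}
Let $E$ be an extension of $k(Y)$ of degree less than $p$. Let $k\subset L\subset E$ be a subfield and let $T\in E$ be transcendental over $L$. Then $[E:L(T)]\geq p$.
\end{prop}

\begin{proof}
Suppose that $[E:L(T)]<p$. The degrees of $E$ and $F$ over $k(Y)$ are coprime, so $E(s)=E\otimes_{k(Y)}F$ is a field. We let $\sigma$ act trivially on $E$, which makes $F\subset E(s)$ a small extension. Let $v$ be an extension to $E(s)$ of the valuation of Lemma \ref{lem:P}. By Lemma \ref{lem:small}, it is invariant and $\kappa(v)\in\cC_n$.

Set $M=L(T,t)\subset E$. The subfields $M(s)\subset M(a,s)$ of $E(s)$ are $\sigma$-stable, and $E(s)$ is a small extension of each of them. The restrictions of $v$ to these two fields are therefore invariant, with residue fields in $\cC_n$. We distinguish two cases.

Suppose first that $t$ is algebraic over $L$. Then $T$ is transcendental over the $\sigma$-stable field $L(s)$, and $\sigma(T)=T$. Thus $M(s)=L(s)(T)$ is $\sigma$-ruled. Since $v(s)>0$, Lemma \ref{lem:vertical} shows that the restriction of $v$ to $M(s)$ has a $\sigma$-ruled residue field. This contradicts Theorem \ref{thm:mass}(ii).

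Suppose next that $t$ is transcendental over $L$. By Lemma \ref{lem:norm} we have $a\notin M$, so that $M(a)$ has an automorphism $\iota$ over $M$ with $\iota(a)=-1-a$. The polynomial $S^{p^n}-t$ is irreducible over $E$, hence over $M(a)$. Consequently $\iota$ extends to an automorphism of $M(a,s)$ fixing $s$, and this extension commutes with $\sigma$.

Let $v_1$ be the restriction of $v$ to $M(a,s)$ and let $v_2=v_1\circ\iota$. Then $v_2$ is invariant, and $\iota$ induces an isomorphism of $\sigma$-fields $\kappa(v_2)\simeq\kappa(v_1)$. Hence $\kappa(v_2)\in\cC_n$. Moreover,
\[
v_2(s)=v_1(s)>0\qquad\text{and}\qquad v_2(a+1)=v_1(-a)>0.
\]
Extend $v_2$ to $E(s)$, and then restrict it to $F$. By Lemma \ref{lem:small}, we obtain an invariant divisorial valuation of $F$ which is positive on $s$ and on $a+1$, and whose residue field lies in $\cC_n$. This contradicts Lemma \ref{lem:Q}.
\end{proof}

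\begin{rem}\label{rem:limit}
Forgetting $y_n$ defines a map $Y\to H^\circ\times\A^{n-1}$ of degree $p$. The proposition is thus optimal for $Y$.
\end{rem}

\section{The degree of irrationality}

\subsection{Specialization}

We now pass from $Y$ to the hypersurfaces which degenerate to it. The argument is a valuation-theoretic version of the one in \cite{CS}.

\begin{prop}\label{prop:specialization}
Let $K$ be an algebraically closed field and let $\cO\subset K$ be a valuation ring of $K$ with residue field $k$. Let $f\in\cO[y_1,\ldots,y_n,t]$ be a polynomial of degree $d$ whose reduction is the polynomial \eqref{eq:Y}. Then the hypersurface $X=\{f=0\}$ over $K$ is integral. If
\[
X\dashleftarrow X'\dashrightarrow Z
\]
are dominant rational maps between $K$-varieties of dimension $n$, and if $Z$ is ruled, then at least one of the two maps has degree at least $p$.
\end{prop}

\begin{proof}
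Let $R$ be the ring of the Gauss extension of the valuation of $K$ to $K(y_1,\ldots,y_n)$ \cite[VI, \S 10.1]{Bourbaki}, and let $\m$ be its maximal ideal. Its residue field is $k(y_1,\ldots,y_n)$. The coefficient of $t^d$ in $f$ is a unit of $\cO$, so $B=R[t]/(f)$ is a free $R$-module of rank $d$. The quotient $B/\m B$ is the field $k(Y)$. Hence $B$ is local with maximal ideal $\m B$.

Dividing a nonzero element of $B$ by a coordinate of least valuation, we see that it is the product of an element of $R$ and a unit of $B$. It follows that $B$ is a domain and a valuation ring. In particular $f$ is irreducible over $K$, and $B$ is a valuation ring of $K(X)$ with residue field $k(Y)$.

Suppose that both maps have degree less than $p$, and write $K(Z)=L(T)$ with $\trdeg(L/K)=n-1$. Extend the valuation defined by $B$ to $K(X')$. Let $E$ be the residue field of this extension, and let $E_1$ and $E_0$ be the residue fields of its restrictions to $L(T)$ and to $L$. By \eqref{eq:fundamental}, we have
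\[
[E:k(Y)]<p\qquad\text{and}\qquad[E:E_1]<p.
\]
In particular $\trdeg(E_1/k)=n$, while $\trdeg(E_0/k)\leq n-1$ by \eqref{eq:trdeg}. By Theorem \ref{thm:ohm}, the field $E_1$ is a rational function field in one variable over a subfield containing $k$. This contradicts Proposition \ref{prop:Y}.
\end{proof}

\begin{thm}\label{thm:main}
Let $K$ be an algebraically closed field and let $p$ be a prime number invertible in $K$. Let $X\subset\PP^{n+1}_K$ be a very general hypersurface of degree $d\geq 2p+2$ and dimension $n\geq 2$. If $X\dashleftarrow X'\dashrightarrow Z$ are dominant rational maps between varieties of dimension $n$, and if $Z$ is ruled, then at least one of the two maps has degree at least $p$.

In particular, every dominant rational map from $X$ to a ruled variety of dimension $n$ has degree at least $p$, and $\irr(X)\geq p$.
\end{thm}

\begin{proof}
Let $k\subset K$ be the algebraic closure of the prime field. Choose an affine equation $f\in K[y_1,\ldots,y_n,t]$ of $X$ whose coefficients $c_\alpha$ are algebraically independent over $k$. There is a homomorphism of $k$-algebras $k[c_\alpha]\to k$ sending $f$ to the polynomial \eqref{eq:Y}. Since $k$ is algebraically closed, it extends to a homomorphism $\cO\to k$, where $\cO$ is a valuation ring of $K$ \cite[Theorem 5.21]{AM}. This homomorphism is surjective, so it identifies the residue field of $\cO$ with $k$. Proposition \ref{prop:specialization} now gives the first assertion. The second one is the case $X'=X$.
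\end{proof}

\subsection{Consequences}

\begin{coro}\label{cor:bounds}
Let $X$ be a very general complex hypersurface of degree $d\geq 6$ and dimension $n\geq 2$. Then
\[
(d-2)/4<\irr(X)\leq d-1.
\]
Moreover, there is a constant $d_0$, independent of $n$, such that $\irr(X)\geq d/2-d^{0.525}$ whenever $d\geq d_0$.
\end{coro}

\begin{proof}
The upper bound is given by projection from a point of $X$. For the lower bounds, apply Theorem \ref{thm:main} to the largest prime $p\leq x$, where $x=(d-2)/2$. Bertrand's postulate gives $p>x/2$. By \cite{BHP}, the interval $[x-x^{0.525},x]$ contains a prime for all large $x$, and $x-x^{0.525}\geq d/2-d^{0.525}$ for large $d$.
\end{proof}

\begin{coro}
For all large $n$, there is a complex Fano manifold of dimension $n$ with degree of irrationality at least $n/2-(n+1)^{0.525}$. For every integer $b$, there is a unirational complex Fano manifold with degree of irrationality at least $b$.
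\end{coro}

\begin{proof}
For the first assertion, take $d=n+1$ in Corollary \ref{cor:bounds}. For the second, choose a prime $p\geq b$, set $d=2p+2$ and take $n+1\geq 2^{d!}$. In this range every smooth complex hypersurface of degree $d$ in $\PP^{n+1}$ is Fano and unirational \cite{BR}, and Theorem \ref{thm:main} applies to a very general one.
\end{proof}

The case $X'\neq X$ of the theorem also bounds the degree of maps to conic bundles, a question studied in \cite{Fiammengo}.

\begin{coro}
Let $X$ be as in Theorem \ref{thm:main}, with $p$ odd. Let $Z$ be a variety of dimension $n$ with a dominant morphism $Z\to S$ whose generic fibre is a smooth conic. Then every dominant rational map $X\dashrightarrow Z$ has degree at least $p$.
\end{coro}

\begin{proof}
The conic has a point over an extension $L$ of $K(S)$ of degree at most $2$, so that $K(Z)\otimes_{K(S)}L=L(T)$. A compositum of $K(X)$ and $L(T)$ over $K(Z)$ has degree at most $2<p$ over $K(X)$, and degree at most $[K(X):K(Z)]$ over $L(T)$. It remains to apply the theorem to a model $X'$ of this compositum.
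\end{proof}

\begin{exem}
Let $p$ be an odd prime, let $d\geq 2p+2$ and let $n\geq 2$. Let $f\in\Z[y_1,\ldots,y_n,t]$ be any polynomial of degree $d$ such that
\[
f\equiv W^2+W+t^d+t^{d-1}+t\pmod 2.
\]
The homomorphism $\Z\to\overline{\FF}_2$ extends to a valuation ring of $\CC$ with residue field $\overline{\FF}_2$, again by \cite[Theorem 5.21]{AM}. Proposition \ref{prop:specialization} then shows that the complex hypersurface $f=0$ has degree of irrationality at least $p$. These polynomials are Zariski dense among all polynomials of degree at most $d$. Hence the bound of Theorem \ref{thm:main} is satisfied by a Zariski dense set of smooth projective hypersurfaces defined over $\Q$.
\end{exem}

\begin{thebibliography}{99}

\bibitem{Abhyankar} S.~Abhyankar, \emph{On the valuations centered in a local domain}, Amer. J. Math. \textbf{78} (1956), 321--348.

\bibitem{AM} M.~F. Atiyah and I.~G. Macdonald, \emph{Introduction to commutative algebra}, Addison-Wesley, 1969.

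\bibitem{BHP} R.~C. Baker, G.~Harman and J.~Pintz, \emph{The difference between consecutive primes, II}, Proc. London Math. Soc. (3) \textbf{83} (2001), 532--562.

\bibitem{BCD} F.~Bastianelli, R.~Cortini and P.~De Poi, \emph{The gonality theorem of Noether for hypersurfaces}, J. Algebraic Geom. \textbf{23} (2014), 313--339.

\bibitem{BDELU} F.~Bastianelli, P.~De Poi, L.~Ein, R.~Lazarsfeld and B.~Ullery, \emph{Measures of irrationality for hypersurfaces of large degree}, Compos. Math. \textbf{153} (2017), 2368--2393.

\bibitem{BR} R.~Beheshti and E.~Riedl, \emph{Linear subspaces of hypersurfaces}, Duke Math. J. \textbf{170} (2021), 2263--2288.

\bibitem{BBPZ} C.~B\"ohning, H.-C. Graf von Bothmer, A.~Pirutka and Z.~Zhang, \emph{Stable irrationality of quartic hypersurfaces}, arXiv:2611.15702.

\bibitem{Bourbaki} N.~Bourbaki, \emph{Commutative algebra, Chapters 1--7}, Springer, 1989.

\bibitem{CS} N.~Chen and D.~Stapleton, \emph{Fano hypersurfaces with arbitrarily large degrees of irrationality}, Forum Math. Sigma \textbf{8} (2020), e24.

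\bibitem{Fiammengo} E.~Fiammengo, \emph{Hypersurfaces that are far from ruled}, arXiv:2611.22972.

\bibitem{Hotchkiss} J.~Hotchkiss, \emph{The rationality problem for hypersurfaces of degree at least five}, arXiv:2610.10509.

\bibitem{Kollar} J.~Koll\'ar, \emph{Nonrational hypersurfaces}, J. Amer. Math. Soc. \textbf{8} (1995), 241--249.

\bibitem{KM} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Tracts in Mathematics 134, Cambridge University Press, 1998.

\bibitem{KPT} M.~Kontsevich, V.~Pestun and Yu.~Tschinkel, \emph{Equivariant birational geometry and modular symbols}, J. Eur. Math. Soc. \textbf{25} (2023), 153--202.

\bibitem{KT} A.~Kresch and Yu.~Tschinkel, \emph{Equivariant Burnside groups and representation theory}, Selecta Math. (N.S.) \textbf{28} (2022), Paper No. 81.

\bibitem{LS} J.~Lange and S.~Schreieder, \emph{On the rationality problem for low degree hypersurfaces}, arXiv:2409.12834.

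\bibitem{Matsusaka} T.~Matsusaka, \emph{Algebraic deformations of polarized varieties}, Nagoya Math. J. \textbf{31} (1968), 185--245.

\bibitem{Merkurjev} A.~Merkurjev, \emph{Steenrod operations and degree formulas}, J. Reine Angew. Math. \textbf{565} (2003), 13--26.

\bibitem{Ohm} J.~Ohm, \emph{The ruled residue theorem for simple transcendental extensions of valued fields}, Proc. Amer. Math. Soc. \textbf{89} (1983), 16--18.

\bibitem{Schreieder} S.~Schreieder, \emph{Stably irrational hypersurfaces of small slopes}, J. Amer. Math. Soc. \textbf{32} (2019), 1171--1199.

\bibitem{Stichtenoth} H.~Stichtenoth, \emph{Algebraic function fields and codes}, second edition, Graduate Texts in Mathematics 254, Springer, 2009.

\end{thebibliography}

\end{document}
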